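# Gluing open negatively curved manifolds along malnormal subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the class of fundamental groups of convex-cocompact manifolds of pinched negative curvature is closed under amalgamated products and HNN-extensions over malnormal quasiconvex subgroups. The gluing isomorphisms are arbitrary, and no finite covers are taken. For the resulting groups, Gromov's question on negatively curved thickenings has a positive answer in all large dimensions. We also show that, after stabilization, the tangent bundle is the only obstruction to deforming one such manifold into a homotopy equivalent one.

## §1. Introduction

Our goal is to construct complete manifolds of pinched negative curvature with a prescribed fundamental group. Belegradek [5] proved that, for fixed dimension and curvature bounds, the manifolds with a given word-hyperbolic fundamental group represent only finitely many tangential homotopy types. This does not say whether any such manifold exists. The existence problem goes back to Gromov (see [2], [5]), who asked whether the thickenings of a finite aspherical complex with word-hyperbolic fundamental group carry complete negatively curved metrics.

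The answer depends on the group. Some infinite word-hyperbolic groups fix a point whenever they act isometrically on a Hadamard manifold [17]. The preprint [20] constructs a word-hyperbolic group with no geometric action on a CAT(0) space. One is thus led to ask which constructions of word-hyperbolic groups can be carried out with Riemannian manifolds. We treat amalgamation along malnormal quasiconvex subgroups.

By a *block* we mean a compact connected Riemannian manifold of dimension at least two with negative sectional curvature and strictly convex, possibly empty, boundary. Let $\mathcal{CC}$ be the class of fundamental groups of blocks. These are precisely the torsion-free convex-cocompact groups of isometries of pinched negatively curved Hadamard manifolds (see §2). In particular, they are CAT($-1$) groups. Subgroups $H_1,\dots,H_l$ of a group form a *malnormal family* if $\gamma H_i\gamma^{-1}\cap H_j\ne 1$ implies $i=j$ and $\gamma\in H_i$.

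**Theorem 1.1.** *Let $\pi$ be the fundamental group of a finite connected graph of groups whose vertex groups belong to $\mathcal{CC}$. Suppose that in each vertex group the incident edge groups form a malnormal family of quasiconvex subgroups, where a loop contributes two members to the family. Then $\pi\in\mathcal{CC}$.*

**Corollary 1.2.** *Let a word-hyperbolic group $\pi$ split as an amalgamated product or an HNN-extension over a malnormal quasiconvex subgroup. Then $\pi\in\mathcal{CC}$ if and only if the vertex groups of the splitting belong to $\mathcal{CC}$.*

The group in Theorem 1.1 is word-hyperbolic by the combination theorem of Bestvina and Feighn [7]. Its geometric counterparts need more special input. Thurston's gluing theorem (see [18]) is three-dimensional. Baker and Cooper [3] glue real hyperbolic manifolds whose metrics already agree on the overlap. Brown [10] glues negatively curved 2-complexes along cyclic subgroups. Hsu and Wise [16] cubulate malnormal amalgams of virtually special groups.

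Theorem 1.1 applies, for instance, to a real hyperbolic and a quaternion hyperbolic closed manifold, with any isomorphism between malnormal quasiconvex free subgroups of their fundamental groups. It also applies to the HNN-extensions of lattices in $Sp(m,1)$ that Canary, Stover and Tsouvalas [11] proved to be nonlinear. It can be iterated.

There are two obstacles. First, the convex core of an edge group is only immersed in the vertex manifold. The usual remedy is a finite cover, which requires separability and changes the group. We raise the dimension instead.

**Theorem 1.3.** *Let $H_1,\dots,H_l$ be a malnormal family of quasiconvex subgroups of $\pi\in\mathcal{CC}$. Then some block with fundamental group $\pi$ contains in its interior pairwise disjoint codimension zero blocks $N_1,\dots,N_l$ such that $\pi_1(N_i)$ maps isomorphically onto a conjugate of $H_i$.*

Second, the two ends of an edge give unrelated geometries to the edge group. Even on a fixed closed manifold, the space of negatively curved metrics can have infinitely many components [13]. The following analog of Mazur's stable diffeomorphism theorem [19] shows that this difficulty disappears after stabilization.

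**Theorem 1.4.** *Let $f:N_0\to N_1$ be a homotopy equivalence of $n$-dimensional blocks with $f^*TN_1\cong TN_0$, and let $d\ge 2n$. Then there is a compact $(n+d)$-manifold $W$ with a smooth path of block metrics $g_s$, $s\in[0,1]$, and there are totally geodesic isometric embeddings $\iota_i:N_i\to(W,g_i)$, $i=0,1$. These embeddings are homotopy equivalences with trivial normal bundles, and $\iota_1\circ f$ is homotopic to $\iota_0$.*

Returning to Gromov's question, we obtain the following.

**Corollary 1.5.** *Let $K$ be a finite aspherical complex whose fundamental group is as in Theorem 1.1. Then there is $n_0$ such that every open thickening of $K$ of dimension $n\ge n_0$ admits a complete convex-cocompact metric of pinched negative curvature.*

By [5], only finitely many of these thickenings can have a given dimension and given curvature bounds. We do not bound $n_0$ in terms of $\dim K$. We also do not know whether malnormality can be dropped from Corollary 1.2 for torsion-free groups.

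**Synopsis of the paper.** In §2 we show that one concave direction on the boundary can be removed. This is a smooth counterpart of a theorem of Alexander, Berg and Bishop [1]; compare [15]. In §3 we develop a version of Anderson's metrics on vector bundles [2]. Theorems 1.3 and 1.4 are proved in §4 and §5. In §6 we prove Theorem 1.1 by changing the metric slowly along a warped neck, an idea used by Farrell and Jones [12]. Thickenings are discussed in §7.

## §2. Three types of convexity

**2.1. Conventions.** Data on a manifold with boundary are tacitly extended a little past the boundary. A smooth function is *strictly convex* if its Hessian is positive definite. A symmetric form is *2-positive* if its trace on every 2-plane is positive.

Let $\mathrm{II}$ be the second fundamental form of the boundary, with the sign that makes it positive for a ball. The boundary is *strictly convex* if $\mathrm{II}$ is positive definite, and *2-convex* if $\mathrm{II}$ is 2-positive. It is *nearly convex* if $\mathrm{II}$ is positive definite on some hyperplane of each tangent space to the boundary. In dimensions at least three, each property implies the next.

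A *defining function* of a block $N$ is a smooth convex function $\psi:N\to[-1,0]$ with zero set $\partial N$ that is strictly convex and has no critical points near $\partial N$. A suitable function of the distance to $\partial N$ is defining, and it can be chosen equal to $-1$ on any given compact subset of the interior. If $N$ is closed, we take $\psi=-1$.

We use three standard formulas. For a 2-plane $P$,
$$e^{2u}K_{e^{2u}g}(P)=K_g(P)-\operatorname{tr}_P\operatorname{Hess}u-|(\nabla u)^{\perp}|^2,\tag{1}$$
where $\perp$ denotes the component normal to $P$. In the metric $e^{2u}g$, the second fundamental form of the boundary of a regular sublevel set of $\Psi$ is a positive multiple of the restriction of
$$\operatorname{Hess}\Psi+\langle\nabla u,\nabla\Psi\rangle g.\tag{2}$$
Finally, consider a metric $dt^2+h_t$ and put $\mathrm{II}=\frac12\partial_th_t$. Every 2-plane has an orthonormal basis $v$, $\cos\vartheta\,w+\sin\vartheta\,\partial_t$, with $v,w$ orthonormal and tangent to a slice. Its curvature is
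$$\begin{aligned}&\cos^2\vartheta\,\big(K_{h_t}(v,w)-\det{}_{v,w}\mathrm{II}\big)+\sin^2\vartheta\,\big(|\mathrm{II}(v,\cdot)|^2-(\partial_t\mathrm{II})(v,v)\big)\\&\qquad\pm2\sin\vartheta\cos\vartheta\,\big((\nabla_v\mathrm{II})(w,v)-(\nabla_w\mathrm{II})(v,v)\big).\end{aligned}\tag{3}$$

The next two lemmas are known; for the first, compare [21].

**Lemma 2.2.** *Every block $N$ embeds isometrically, as a deformation retract, in a complete manifold $\hat N$ of pinched negative curvature that is diffeomorphic to the interior of $N$.*

*Proof.* Add a thin outer collar $0\le t<\delta$, where $t$ is the distance to $N$. We may assume that on the collar the curvature is negative and $t$ is convex. Multiply the metric by $e^{2u(t)}$, where $u$ is convex, vanishes for $t\le0$, and equals $c-\log(\delta-t)$ near $t=\delta$. The new metric is complete. By (1), its curvature is negative and tends to $-e^{-2c}$ at infinity. ∎

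The preimage of $N$ in the universal cover of $\hat N$ is connected and locally convex, hence convex. So $N$ is aspherical and $\pi_1(N)$ is convex-cocompact.

**Lemma 2.3.** *Let $X$ be a Hadamard manifold of pinched negative curvature. For every $\lambda$ there is $\sigma$ with the following property. Each nonempty $\lambda$-quasiconvex set $Z\subset X$ lies in a closed convex set $C$ that has smooth, strictly convex boundary and is contained in the $\sigma$-neighborhood of $Z$. If a discrete torsion-free group of isometries preserves $Z$, then $C$ can be chosen invariant.*

*Proof.* The closed convex hull of $Z$ lies in a uniform neighborhood of $Z$ [8, 2.5.4]. Outside the hull, the squared distance to it is strictly convex in the sense of Greene and Wu. By [14], it can be uniformly approximated there by a smooth strictly convex function. Add a regular sublevel set of this function to the hull and take the component containing the hull. In the equivariant case, approximate in the quotient. ∎

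Applied to orbits, Lemma 2.3 gives the description of $\mathcal{CC}$ in §1. It also shows that $\mathcal{CC}$ is closed under passing to quasiconvex subgroups.

**Lemma 2.4.** *Let $W$ be a compact connected manifold of dimension at least three.*

(a) *If $W$ has a negatively curved metric with nearly convex boundary, then it has a block metric.*

(b) *If two block metrics on $W$ are joined by a smooth path of negatively curved metrics with nearly convex boundary, then they are joined by a smooth path of block metrics.*

*Proof.* Let $g$ be as in (a), with curvature at most $-3c<0$. Near the boundary write $g=dt^2+h_t$, $t\le0$, and let $\mathrm{II}_0$ be the second fundamental form at $t=0$. Its second lowest eigenvalue is everywhere greater than some $\epsilon>0$. Choose a smooth function $F\ge0$ that vanishes on $[\epsilon,\infty)$ and satisfies $x+F(x)>0$ for all $x$. Applying $F$ to the shape operator gives a smooth semidefinite form $B$ of rank at most one, and $\mathrm{II}_0+B>0$.

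Any 2-plane $P$ tangent to $\partial W$ has an orthonormal basis $v,w$ with $w$ orthogonal to a lowest eigenvector. Then $B(w,\cdot)=0$ and $\mathrm{II}_0(w,w)>0$. Hence, for $x\ge0$,
$$\det{}_P(\mathrm{II}_0+xB)=\det{}_P\mathrm{II}_0+xB(v,v)\,\mathrm{II}_0(w,w)\ge\det{}_P\mathrm{II}_0.$$
Put $S=B+2\epsilon'h_0$, with $\epsilon'>0$ so small that $\det_P(\mathrm{II}_0+xS)\ge\det_P\mathrm{II}_0-c$ for all $P$ and all $x\in[0,1]$.

Fix a smooth nondecreasing function $\chi$ that vanishes on $(-\infty,-1]$ and has $\chi(0)=1$. For small $\delta>0$, let $\theta$ be the primitive of $e^{t/\delta}\chi(t/\delta)$ that vanishes for $t\le-\delta$. For $t\le0$ we have $0\le\theta\le\delta$, $0\le\theta'\le1$ and $\theta''\ge\theta'/\delta$. Consider
$$g^\tau=g+2\tau\theta(t)S,\qquad\tau\in[0,1].$$
The metrics on the slices change by $O(\delta)$ in $C^2$, and their second fundamental forms change by $\tau\theta'S$. By (3), there is $C$ independent of $\delta$ and $\tau$ such that the curvature of $g^\tau$ is at most
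$$-2c+C\delta+C\tau\theta'|\sin\vartheta|-\epsilon'\tau\theta''\sin^2\vartheta\ \le\ -2c+C\delta+\frac{C^2\delta}{4\epsilon'}.$$
This is negative for small $\delta$. The boundary has second fundamental form $\mathrm{II}_0+\tau S$. So $g^1$ is a block metric, which proves (a). If $g$ is itself a block metric, then so is every $g^\tau$.

For a path $g_s$, all constants can be chosen independent of $s$. Concatenating and reparametrizing the paths $g_0^\tau$, $g_s^1$ and $g_1^{1-\tau}$ proves (b). ∎

## §3. Bundles with small fibers

**3.1. The metrics $G_L$.** Let $p:E\to B$ be a submersion to a negatively curved manifold $(B,g)$, with base and fibers of dimension at least two. Fix a horizontal distribution, a smooth family $k$ of negatively curved metrics on the fibers, and a smooth function $\Phi$ on $E$, called the *potential*. Extend $k$ by zero on horizontal vectors and put
$$\bar G_L=p^*g+L^2k,\qquad G_L=e^{2L^2\Phi}\,\bar G_L .$$
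We write $\nabla_k$ and $\operatorname{Hess}_k$ for derivatives along the fibers. All estimates below are uniform on compact sets and in compact smooth families of data.

Let $\nabla^L$ be the Levi-Civita connection of $\bar G_L$, and let $Y,Z$ be projectable fields. By the Koszul formula, the vertical part of $\nabla^L_YZ$ is independent of $L$. Its horizontal part is the lift of $\nabla_{p_*Y}p_*Z$ plus $L^2$ times a fixed tensor. Thus $\nabla^L=\nabla^0+L^2\Theta$ for a torsion-free connection $\nabla^0$ and a tensor $\Theta$. The Hessian $\operatorname{Hess}^0$ of $\nabla^0$ has the following properties.

(i) On vertical vectors it equals $\operatorname{Hess}_k$.

(ii) For a function $\psi$ on $B$, $\operatorname{Hess}^0(\psi\circ p)=p^*\operatorname{Hess}\psi$.

(iii) If horizontal transport preserves both $k$ and $\Psi$, then horizontal vectors lie in the kernel of $\operatorname{Hess}^0\Psi$.

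For (iii), note that $\operatorname{Hess}^0\Psi(Z,Y)=-(\nabla^0_ZY)\Psi$ when $Y$ is horizontal. If $Z$ is vertical, the vertical part of $\nabla^0_ZY$ vanishes. If $Z$ is horizontal, it is half that of $[Z,Y]$, and $[Z,Y]\Psi=0$.

Let $Q^L_\Psi$ be the form (2) for the metric $\bar G_L$ and $u=L^2\Phi$. As $L\to0$, it converges to
$$Q_\Psi=\operatorname{Hess}^0\Psi+\langle\nabla_k\Phi,\nabla_k\Psi\rangle\,p^*g.\tag{4}$$
So if $Q_\Psi$ is positive definite along a compact regular level of $\Psi$, that level is strictly convex in $G_L$ for small $L$.

Let $Y$ be a unit horizontal vector and $U$ a $k$-unit vertical vector at the same point. Horizontal transport along the geodesic with velocity $p_*Y$ pulls $k$ back to a path of metrics near this point of the fiber. Denote its derivatives at time zero by $\dot k$ and $\ddot k$, and put
$$m(Y,U)=\operatorname{Hess}_k\Phi(U,U)+\tfrac12\ddot k(U,U)-\tfrac14|\dot k(U,\cdot)|^2 .$$

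**Lemma 3.2.** *Suppose that on a compact set $D\subset E$ the fibers have curvature at most $-\kappa<0$, that $|\nabla_k\dot k|\le\tau$, and that $m>4\tau^2/\kappa$. Then $G_L$ is negatively curved on $D$ for all small $L$.*

*Proof.* Given a 2-plane, choose a $\bar G_L$-orthonormal basis that diagonalizes $p^*g$. It has the form $c_iY_i+s_iU_i$, $i=1,2$. Here $c_i,s_i\ge0$, the $Y_i$ are orthonormal and horizontal, and the $U_i$ are orthonormal and vertical. The bivector of the plane is
$$h\,Y_1\wedge Y_2+n_1\,Y_1\wedge U_2+n_2\,U_1\wedge Y_2+v\,U_1\wedge U_2,$$
where $h=c_1c_2$, $n_1=c_1s_2$, $n_2=s_1c_2$ and $v=s_1s_2$. Note that $n_1n_2=hv$ and $h^2+n_1^2+n_2^2+v^2=1$.

The curvature of $\nabla^L$ is bounded in a fixed frame. Hence, on $\bar G_L$-unit vectors, a component of the Riemann tensor with $j\ge1$ vertical entries is $O(L^{2-j})$. The formulas of O'Neill, Gauss and Codazzi [6, Ch. 9] give, for some $c>0$,
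$$K(Y_1,Y_2)\le-c,\qquad K(U_1,U_2)\le-\kappa L^{-2}+O(1),\qquad|R(U_1,U_2,U_i,Y_j)|\le\tau L^{-1}+O(L).$$
They also give $K(Y,U)=-\frac12\ddot k(U,U)+\frac14|\dot k(U,\cdot)|^2+O(L^2)$ for $k$-unit $U$.

By (i), the trace of $\operatorname{Hess}(L^2\Phi)$ on our plane is $\sum_is_i^2\operatorname{Hess}_k\Phi(LU_i,LU_i)+O(L)$. Here $s_1^2=n_2^2+v^2$ and $s_2^2=n_1^2+v^2$. Let $m_0$ be the minimum of $m$ over $D$. By (1), the $G_L$-curvature of the plane, multiplied by $e^{2L^2\Phi}$, is at most
$$-ch^2-(\kappa L^{-2}-C)v^2-m_0(n_1^2+n_2^2)+Chv+2\tau L^{-1}v(n_1+n_2)+CL.$$
Use $Chv\le\frac c2h^2+C'v^2$ and $2\tau L^{-1}vn_i\le\frac\kappa4L^{-2}v^2+\frac{4\tau^2}\kappa n_i^2$. The expression is then at most
$$-\tfrac c2h^2-\big(\tfrac\kappa2L^{-2}-C-C'\big)v^2-\big(m_0-\tfrac{4\tau^2}\kappa\big)(n_1^2+n_2^2)+CL,$$
which is negative for small $L$. ∎

**Lemma 3.3.** *Let $B$ be a block whose defining function $\psi$ is strictly convex on $\{\psi\ge-\epsilon\}$. Let $r^2\ge0$ be a smooth function on $E$ that is strictly convex on the fibers, with $\nabla_kr^2\neq0$ where $r>0$. Put $\Phi=\Lambda r^2$ and $F=\psi\circ p+\mu r^2$, where $\mu>0$. Let $D\subset E$ be compact.*

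*If $\Lambda$ is large and then $L$ is small, $G_L$ is negatively curved on $D$, and $Q^L_F$ is positive definite on $D\cap\{F\ge-\epsilon\}$.*

*Proof.* The first claim follows from Lemma 3.2, since $m\to\infty$ as $\Lambda\to\infty$. For the second, consider
$$Q_F=p^*\operatorname{Hess}\psi+\mu\operatorname{Hess}^0r^2+\Lambda\mu|\nabla_kr^2|^2\,p^*g.$$
This form is positive definite on vertical vectors. So at a point with $r>0$ it is positive definite once $\Lambda$ is large. At a point with $r=0$ and $F\ge-\epsilon$, the function $r^2$ has a minimum and $\psi$ is strictly convex, so $Q_F$ is positive definite for every $\Lambda$. Since $Q_F$ is nondecreasing in $\Lambda$, compactness finishes the proof. ∎

**3.4. The blocks $N\{\xi\}$.** Let $N$ be a block with defining function $\psi$. Let $\xi$ be a Euclidean vector bundle over $N$ of rank at least two, with a metric connection. Denote the norm by $r$, and give each fiber the hyperbolic metric in normal coordinates. With the potential $\Lambda r^2$, set
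$$N\{\xi\}=\big(\{\psi+\mu r^2\le0\},\,G_L\big).$$
By Lemma 3.3, this is a block for any $\mu>0$, provided $\Lambda$ is large and then $L$ is small. It is a disc bundle over $N$ with rounded corners, and its tangent bundle is the pullback of $TN\oplus\xi$. The zero section is isometric to $N$. It is totally geodesic, being the fixed set of the isometry $-1$. We write $N\{\mathbb R^d\}$ when the bundle and the connection are trivial.

Taking $\xi$ complementary to $TN$, we see that every group in $\mathcal{CC}$ is the fundamental group of a parallelizable block.

## §4. Separating malnormal subgroups

**Proposition 4.1.** *Theorem 1.3 holds. Moreover, the ambient block can be chosen parallelizable and of any sufficiently large dimension.*

We shall lift the immersed convex cores to disjoint sections of a bundle, and choose a potential with a local minimum along each section. Such a potential is not convex on the fibers over the overlaps of the cores. By malnormality the overlaps are bounded in the universal cover, so they carry strictly convex functions. Warping the fibers by these functions makes up for the loss.

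*Proof.* Let $M$ be a parallelizable block with fundamental group $\pi$, and let $X$ be the universal cover of $\hat M$. By Lemma 2.3, there are convex $H_i$-invariant sets $C_i\subset X$ such that $C_i/H_i$ is a block. For $w=\gamma H_i$ in $\mathcal W=\bigsqcup_i\pi/H_i$, put $C_w=\gamma C_i$, and let $C_w^j$ be its closed $j$-neighborhood.

The family $\{C^4_w\}$ is locally finite. Hence the stabilizer of a pair $(w,w')$ acts cocompactly on $C^4_w\cap C^4_{w'}$. For $w\ne w'$ this stabilizer is trivial, so the intersection is compact. Enlarging $M$ inside $\hat M$, we may assume that its defining function $\psi$ equals $-1$ on the images of all $C_w^4$. All choices below are made $\pi$-equivariantly.

*Step 1: the bundle.* Choose finitely many smooth functions $\rho_1,\dots,\rho_d$ on $\bigsqcup_iX/H_i$ such that $\sum\rho_j^2=1$ on the compact set $\bigsqcup_iC_i^4/H_i$, and the support of each $\rho_j$ injects into $X/\pi$. We may increase $d$ by adding zero functions. The map $(\rho_1,\dots,\rho_d)$ lifts to unit vector functions $e_w:C^4_w\to\mathbb R^d$.

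Let $x\in C^4_w\cap C^4_{w'}$ with $w\ne w'$. The corresponding two points of $\bigsqcup_iX/H_i$ are distinct and have the same image in $X/\pi$. Therefore, near $x$, the vectors $e_w$ and $e_{w'}$ involve disjoint sets of coordinates.

Take cutoff functions $\tilde\chi_w$ equal to $1$ on $C^3_w$ and supported in the interior of $C^4_w$. On $E=M\times\mathbb R^d$ use the metric connection with connection form
$$\sum_w\tilde\chi_w\,\big(e_w\,de_w^T-de_w\,e_w^T\big).$$
Then $e_w$ is parallel over $C_w^3$.

Give $\mathbb R^d$ the hyperbolic metric $k_0$ by sending $y$ to the point $(y_0,y)$ of the hyperboloid, where $y_0=\sqrt{1+|y|^2}$. Put $y_w=\langle y,e_w\rangle$, and let $r_w$ be the hyperbolic distance from $y$ to $e_w$. Horizontal transport preserves $k_0$ and $|y|$. Over $C_w^3$ it also preserves $y_w$ and $r_w$.

*Step 2: a convex potential.* Take cutoff functions $0\le\chi_w\le1$ equal to $1$ on $C_w$ and supported in $C^1_w$. Put
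$$\Phi_0=\Big(|y|^2-\sum_w\chi_wy_w^2\Big)+\Big(y_0-\sqrt2\sum_w\chi_wy_w\Big)^2+\theta(|y|^2).$$
Here $\theta\ge0$ is smooth and convex and vanishes exactly on $(-\infty,4]$. We take $\theta'(9)$ so large that the radial derivative of $\Phi_0$ is positive on $\{|y|=3\}$.

On each fiber, the first two terms are sums of squares of linear functions $\ell$ of $(y_0,y)$. For such a function, $\operatorname{Hess}_{k_0}\ell^2=2\,d\ell\otimes d\ell+2\ell^2k_0$. Hence $\Phi_0\ge0$ is convex on the fibers, and strictly so outside its compact zero set $Z$.

At a point $(x,y)\in Z$, the vector $y$ is a combination of those $e_w$ with $\chi_w(x)=1$, and $\sqrt2\sum y_w=y_0$. So either at least two of the $y_w$ are nonzero, or the point belongs to
$$Z_0=\{(x,e_w(x)):\chi_w(x)=1\}\subset Z.$$
The sections $e_w$ are disjoint. So there is a smooth function $\Phi_1$ on $E$ and an open neighborhood $O$ of $Z_0$ on which $\Phi_1$ equals the appropriate $r_w^2$.

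*Step 3: warping the fibers.* For $w\ne w'$, choose a smooth function $q_{ww'}$ on $X$ that is supported in $C^2_w\cap C^2_{w'}$ and strictly convex on $C^1_w\cap C^1_{w'}$. A cutoff of the squared distance to a point will do. The choice can be made equivariantly because $\pi$ acts freely on such pairs.

By compactness, there is $\sigma>0$ such that at each point of $Z\setminus O$ some product $|y_wy_{w'}|$ with $w\neq w'$ exceeds $\sigma$. Let $\zeta\ge0$ be smooth with zero set $[-\sigma,\sigma]$, and put
$$q=\sum_{w\ne w'}\zeta(y_wy_{w'})\,q_{ww'} .$$
This function vanishes near $Z_0$. Its second derivative along a horizontal geodesic with unit velocity $Y$ is
$$\ddot q=\sum_{w\ne w'}\zeta(y_wy_{w'})\operatorname{Hess}q_{ww'}(Y,Y).$$
On $Z$, the inequality $y_w\ne0$ forces $x\in C_w^1$. Thus $\ddot q\ge0$ on $Z$, and $\ddot q>0$ on $Z\setminus O$. Since $\Phi_1$ is strictly convex on the fibers within $O$, we can fix $\epsilon>0$ such that
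$$\ddot q+\epsilon\operatorname{Hess}_{k_0}\Phi_1(U,U)>0\quad\text{on }Z\text{, for all unit }Y,U.\tag{5}$$

We apply §3 on $D=\{\psi+|y|^2/9\le0\}$, with
$$k=e^{2\eta q}k_0,\qquad\Phi=\Phi_0+\eta\epsilon\Phi_1 .$$
As a function of unit $Y$ and $k_0$-unit $U$, the quantity $m$ becomes
$$m_\eta=\frac{\operatorname{Hess}_k\Phi(U,U)}{k(U,U)}+\eta\ddot q+\eta^2\dot q^2 .$$
At $\eta=0$ it is nonnegative, and it can vanish only over $Z$. There $d\Phi_0=0$, so the Hessian of $\Phi_0$ does not depend on the metric. Hence, at such a zero, $\partial_\eta m_\eta$ is the left side of (5).

By compactness, $m_\eta\ge c\eta$ on $D$ for some $c>0$ and all small $\eta>0$. On the other hand, $|\nabla_k\dot k|=O(\eta)$, and the fibers have curvature at most $-1/2$. So for small $\eta$ the hypothesis of Lemma 3.2 holds, and $G_L$ is negatively curved on $D$ once $L$ is small.

*Step 4: convexity.* Let $\Psi=\psi+|y|^2/9$. For $\eta=0$, formula (4) and properties (i)–(iii) give
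$$Q_\Psi=p^*\operatorname{Hess}\psi+\tfrac19\operatorname{Hess}_k|y|^2+\tfrac19\langle\nabla_k\Phi_0,\nabla_k|y|^2\rangle\,p^*g .$$
Consider a point of $\partial D$. If $\psi=-1$, then $|y|=3$ and the last coefficient is positive. If $\psi>-1$, then $\Phi_0=1+2|y|^2+\theta(|y|^2)$, and the coefficient is positive unless $y=0$. In that case we are over $\partial M$, where $\psi$ is strictly convex. So $Q_\Psi$ is positive definite on $\partial D$, and this persists for small $\eta>0$. Fix such an $\eta$.

Let $\psi_w$ be the lift to $C_w$ of a defining function of $C_i/H_i$, and set
$$\tilde N_w=\{(x,y):x\in C_w,\ \psi_w(x)+\mu r_w^2\le0\}.$$
For large $\mu$ these sets are pairwise disjoint, and they project into the interior of $D\cap O\cap\{q=0\}$. So they descend to disjoint submanifolds $N_i\subset D$ that carry the subgroups $H_i$. The form (4) for $\psi_w+\mu r_w^2$ is
$$p^*\operatorname{Hess}\psi_w+\mu\operatorname{Hess}_kr_w^2+\mu\langle\nabla_k\Phi,\nabla_kr_w^2\rangle\,p^*g.$$
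On each fiber over $C_w$, the function $\Phi_0$ is $k_0$-convex with a minimum at $e_w$. Hence the inner product is at least $4\eta\epsilon r_w^2$, and the form is positive definite on $\partial\tilde N_w$.

For small $L$, therefore, $D$ and all $N_i$ are blocks. The block $D$ is parallelizable, has dimension $\dim M+d$, and deformation retracts to $M$. ∎

## §5. Deforming one metric into another

Call two blocks *deformation equivalent* if, after they are identified by a diffeomorphism, their metrics are joined by a smooth path of block metrics.

**Proposition 5.1.** *Let $f:N\to N'$ be a homotopy equivalence of blocks with homotopy inverse $f'$. Let $\xi\cong f^*TN'$ and $\xi'\cong f'^*TN$ be Euclidean bundles with metric connections. If $\mu$ is large, then $\Lambda$ is large, and then $L$ is small, the blocks $N\{\xi\}$ and $N'\{\xi'\}$ are deformation equivalent by a diffeomorphism in the homotopy class of $f$.*

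Identify both fundamental groups with one group $H$. Let $(X,g)$ and $(X',g')$ be the universal covers of $\hat N$ and $\hat N'$, and let $\tilde N,\tilde N'$ be the preimages of $N,N'$. We may assume that $f$ and $f'$ are smooth and map into the interiors. Let $\phi$ and $\phi'$ be their equivariant lifts; these are quasi-isometries. The functions
$$r(x,y)=d(y,\phi(x)),\qquad r'(x,y)=d(x,\phi'(y))$$
descend to proper functions on $E=(\tilde N\times\tilde N')/H$, and their squares are smooth.

The deformation will pass through the product metrics $a^2g+b^2g'$. For this we need a compact domain in $E$ whose boundary is 2-convex for all $a,b>0$ at once. The next two lemmas provide it.

**Lemma 5.2.** *There are a constant $A>1$ and an $H$-invariant family of pairs of closed convex sets $C_w\subset X$, $C'_w\subset X'$ with smooth boundaries, such that $\alpha_w=d(\cdot,C_w)$ and $\beta_w=d(\cdot,C'_w)$ have the following properties on $\tilde N\times\tilde N'$.*

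(a) *If $\alpha_w(x)\beta_w(y)>0$, then $\beta_w(\phi(x))=0$, and both $\alpha_w(x)$ and $\beta_w(y)$ are at most $A(r(x,y)+1)$.*

(b) *On a compact set, only finitely many of the products $\alpha_w\beta_w$ are not identically zero.*

(c) *For each $(x,y)$ there is $w$ such that both $\alpha_w(x)$ and $\beta_w(y)$ are at least $r(x,y)/A-A$.*

*Proof.* Fix an $H$-orbit in $\tilde N$. Choose $\delta>0$ such that this orbit is $\delta$-dense, $\phi(\tilde N)$ is $\delta$-dense in $\tilde N'$, and any four points of $\tilde N$ satisfy
$$d(x,o_1)+d(z,o_2)\le\max\{d(x,z)+d(o_1,o_2),\ d(x,o_2)+d(z,o_1)\}+2\delta .$$
Let $w=(o_1,o_2)$ range over the pairs of orbit points at distance at most $8\delta$. Put $b_w=d(\cdot,o_1)-d(\cdot,o_2)$. The four point inequality shows that
$$b_w(x)-b_w(z)>2\delta\quad\Longrightarrow\quad d(x,o_1)+d(z,o_2)\le d(x,z)+10\delta .\tag{6}$$

The subsets $Z_w=\{b_w\le\delta\}$ and $Z'_w=\{b_w\ge-\delta\}$ of $\tilde N$ are star-shaped about $o_1$ and $o_2$ respectively. So they are uniformly quasiconvex, and by the Morse lemma so are the sets $\phi(Z'_w)$. Apply Lemma 2.3 to $Z_w$ to get $C_w$, and to the closed $\delta$-neighborhood of $\phi(Z_w')$ to get $C'_w$. Do this once for each $H$-orbit of indices, and translate.

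Given $(x,y)$, pick $z\in\tilde N$ with $d(\phi(z),y)\le\delta$. Each of $d(x,z)$ and $r(x,y)$ is bounded by a fixed affine function of the other.

Suppose $\alpha_w(x)\beta_w(y)>0$. Then $b_w(x)>\delta$ and $b_w(z)<-\delta$. Hence $\phi(x)\in C'_w$ and $z\in C_w$, which gives (a). Also (6) bounds $d(x,o_1)$, which gives (b).

For (c) we may assume $d(x,z)\ge6\delta$. Take the two points of $[z,x]$ at distance $3\delta$ from the midpoint. Let $o_1$ be an orbit point within $\delta$ of the one nearer to $z$, and $o_2$ an orbit point within $\delta$ of the other. Then $b_w(x)\ge4\delta$ and $b_w(z)\le-4\delta$. By (6), both $d(x,Z_w)$ and $d(z,Z'_w)$ are at least $d(x,z)/2-10\delta$. Since $C_w$ and $C'_w$ lie in uniform neighborhoods of $Z_w$ and $\phi(Z'_w)$, this gives (c). ∎

Hessians on $X\times X'$ are the same for all the metrics $a^2g+b^2g'$, although their traces are not.

**Lemma 5.3.** *There is $R_0$ such that, wherever $\alpha_w,\beta_w\ge R_0$, the Hessian of $(\alpha_w\beta_w)^2$ is 2-positive with respect to $a^2g+b^2g'$ for all $a,b>0$.*

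*Proof.* Drop the index $w$, and put $\omega=d\alpha/\alpha$ and $\omega'=d\beta/\beta$. The Hessian is $2(\alpha\beta)^2$ times
$$\frac{\operatorname{Hess}\alpha}\alpha+\frac{\operatorname{Hess}\beta}\beta+\big(\omega^2+4\omega\omega'+\omega'^2\big).$$
Let $\Pi$ be the plane spanned by $\nabla\alpha$ and $\nabla\beta$. The first two terms have $\Pi$ in their kernel, and the third has $\Pi^\perp$ in its kernel.

By Riccati comparison, there is $c>0$ with $\operatorname{Hess}\alpha\ge c(g-d\alpha\otimes d\alpha)$ where $\alpha\ge1$, and likewise for $\beta$. So every eigenvalue on $\Pi^\perp$ is at least
$$c\,\min\{1/(a^2\alpha),\,1/(b^2\beta)\}.$$
On $\Pi$ the form has positive trace, and it is bounded below both by $-3\omega^2$ and by $-3\omega'^2$. So its eigenvalues there are at least
$$-3\min\{1/(a^2\alpha^2),\,1/(b^2\beta^2)\}.$$
If $\alpha,\beta>\max\{1,3/c\}$, the sum of any two eigenvalues is therefore positive. ∎

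*Proof of Proposition 5.1. Step 1: the domains.* Let $\psi,\psi'$ be the defining functions. Fix $0<\epsilon<1/3$ such that they are strictly convex where they are at least $-2\epsilon$, and such that $\psi'\circ f<-3\epsilon$ and $\psi\circ f'<-3\epsilon$. Consider the functions
$$F_w=R^{-4}(\alpha_w\beta_w)^2-1,\qquad F_\nu=\psi(x)+\nu r^2,\qquad F'=\psi'(y)+\nu_0r'^2,$$
where $\nu_0\le\nu\le\mu$. We call them *constraints*, and call a constraint *active* where it is at least $-\epsilon$. We now choose $R$ and $\nu_0$.

Let $E_0\subset E$ be the set where all $F_w\le0$. By 5.2(c), $r\le A(R+A)$ on $E_0$, so $E_0$ is compact. Where $F_w$ is active we have $\alpha_w\beta_w\ge R^2/2$. So 5.2(a) gives
$$A(r+1)\ge R/2,\qquad\alpha_w,\beta_w\ge\frac{R^2}{2A(r+1)}.$$
Fix $R$ so large that no $F_w$ is active on $\{r\le1\}\cup\{r'\le1\}$, and Lemma 5.3 applies wherever $F_w$ is active in $E_0$.

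Next take $\nu_0$ so small that $\nu_0r^2<\epsilon$ and $\nu_0r'^2<\epsilon$ on $E_0$, and such that $F_{\nu_0}$ and $F'$ are strictly convex where they are active in $E_0$. This is possible because $\psi$ is then strictly convex in $x$ while $r^2$ is strictly convex in $y$, and symmetrically for $F'$.

After decreasing $\nu_0$, every constraint $F$ that is active at a point of $E_0$ satisfies
$$\langle\nabla_yr^2,\nabla_yF\rangle>0,\quad\text{unless }F=F_\nu\text{ and }r=0.\tag{7}$$
For $F_\nu$ this is clear. For $F_w$ it holds because $\beta_w$ is convex and vanishes at $\phi(x)$. For $F'$, convexity of $\psi'$ gives
$$\langle\nabla_yr^2,\nabla_y\psi'\rangle\ge2\big(\psi'(y)-\psi'(\phi(x))\big)\ge2\epsilon,$$
and the remaining term is $O(\nu_0)$. We also arrange the statement symmetric to (7), with the roles of $x$ and $y$ exchanged. For $F_w$, this holds for large $R$ by convexity of $\alpha_w$. Indeed, $\alpha_w(x)$ is large, while $\alpha_w(\phi'(y))$ is bounded independently of $R$ by 5.2(a) applied at $(\phi'(y),y)$.

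Let $\theta\ge0$ be smooth and convex, with zero set $(-\infty,-\epsilon]$ and $\theta(0)=1$. Put
$$\Psi_\nu=\theta(F_\nu)+\theta(F')+\sum_w\theta(F_w),\qquad D_\nu=\{\Psi_\nu\le1\}\subset E_0.$$
By 5.2(b), $\Psi_\nu$ is smooth. By (7), its derivative along $\nabla_yr^2$ is positive on $\{\Psi_\nu=1\}$, except where $r=0$. At those points only $F_\nu$ is active, $x$ lies on the boundary, and $dF_\nu=d\psi\ne0$. So the $D_\nu$ form a smooth family of compact manifolds with boundary. For large $\mu$, no other constraint is active on $\{F_\mu\le0\}$, and so $D_\mu=\{F_\mu\le0\}$.

*Step 2: the middle of the path.* We have $\operatorname{Hess}\Psi_{\nu_0}\ge\sum\theta'(F)\operatorname{Hess}F$, summed over the constraints. Thus $\partial D_{\nu_0}$ is 2-convex for every metric $a^2g+b^2g'$. These metrics join $g+L^2g'$ to $L^2g+g'$. They are nonpositively curved, and their flat 2-planes are exactly those spanned by one vector from each factor.

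*Step 3: the ends of the path.* Regard $E$ as a flat bundle $p:E\to N$ with fiber metric $k=g'$, so that $\bar G_L=g+L^2g'$. Use the potential $\lambda r^2$. We join $(D_{\nu_0},\bar G_L)$ to $N\{\xi\}$ in three stages.

1. On $D_{\nu_0}$, increase $\lambda$ from $0$ to $\Lambda$.
2. With $\lambda=\Lambda$, increase $\nu$ from $\nu_0$ to $\mu$.
3. Use the exponential map at $\phi(x)$ to identify $D_\mu$ with the subset $\{\psi+\mu r^2\le0\}$ of $\xi$. Deform the fiber metrics and the horizontal distribution linearly to those of 3.4.

In stage 3, both fiber metrics are written in normal coordinates, so the curvature at the origin varies linearly. Hence, for large $\mu$, all intermediate fiber metrics are negatively curved on $D_\mu$ and make $r^2$ strictly convex. Fix such a $\mu$, and take $\Lambda$ large enough for Lemma 3.3 to apply throughout stages 2 and 3. For small $L$, the curvature is then negative in these two stages, and the boundary is strictly convex in stage 3.

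We check that the boundary is 2-convex in stages 1 and 2. Since $Q^L_{\Psi_\nu}\ge\sum\theta'(F)Q^L_F$, it suffices to show that $Q^L_F$ is 2-positive for each active constraint. For $F=F_w$ or $F=F'$,
$$Q^L_F=\operatorname{Hess}F+\lambda\big(\langle\nabla_yr^2,\nabla_yF\rangle+O(L^2)\big)\bar G_L .$$
The first term is 2-positive, and the second is nonnegative for small $L$ by (7). For $F=F_\nu$, the limit form $Q_F$ is positive definite. In stage 1 this follows from the strict convexity of $F_{\nu_0}$, and in stage 2 from the proof of Lemma 3.3.

It remains to consider the curvature in stage 1. Use the notation of the proof of Lemma 3.2. By (1), the curvature is at most a positive multiple of
$$-ch^2-\lambda(2s_1^2+2s_2^2-CL)\ \le\ -\lambda\Big(\frac c\Lambda h^2+2s_1^2+2s_2^2-CL\Big).$$
Since $h^2+s_1^2+s_2^2\ge1$, this is negative for all $\lambda\in(0,\Lambda]$ once $L$ is small.

The symmetric construction joins $(D_{\nu_0},L^2g+g')$ to $N'\{\xi'\}$.

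*Step 4: removing the flat planes.* We now have a path from $N\{\xi\}$ to $N'\{\xi'\}$ through nonpositively curved manifolds with 2-convex boundary. Flat planes occur only in the part described in Step 2. Let $\chi(s)$ be a cutoff in the path parameter that equals $1$ on this part and is supported close to it. Add $\delta\chi(s)\,r^2\,p^*g$ to the metrics.

Consider a flat plane spanned by $v\in TX$ and $w\in TX'$. The tensor $p^*g$ is parallel for a product metric and vanishes on $w$. So the derivative of the unnormalized sectional curvature with respect to $\delta$, at $\delta=0$, is
$$-\tfrac12\operatorname{Hess}(r^2)(w,w)\,g(v,v)<0.$$
By compactness, for small $\delta>0$ all metrics in the path are negatively curved, and the boundaries remain 2-convex.

Identify the domains by an isotopy in $E$, reparametrize the path to be smooth, and apply Lemma 2.4(b). The resulting diffeomorphism respects the identifications of the fundamental groups with $\pi_1(E)=H$. So it lies in the homotopy class of $f$. ∎

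*Proof of Theorem 1.4.* Since $d\ge2n$, there is a bundle $\zeta$ of rank $d-n$ with $TN_0\oplus\zeta$ trivial. The block $N'=N_0\{\zeta\}$ is parallelizable of dimension $d$. The bundles $TN_0$ and $TN_1$ pull back to the same bundle $\xi'$ over $N'$. By Proposition 5.1, for a common choice of parameters, both $N_0\{\mathbb R^d\}$ and $N_1\{\mathbb R^d\}$ are deformation equivalent to $N'\{\xi'\}$. Take $\iota_0$ and $\iota_1$ to be the zero sections. ∎

## §6. Graphs of groups

**Proposition 6.1.** *Let $M$ be a finite disjoint union of $n$-dimensional blocks. Let $N_e$ be finitely many compact connected $n$-manifolds with nonempty boundary, each with a smooth path $g_s$ of block metrics. Let $j_{e,i}:(N_e,g_i)\to M$, $i=0,1$, be isometric embeddings into the interior with pairwise disjoint images. Suppose that the space obtained by attaching the cylinders $N_e\times[0,1]$ to $M$ along these maps is connected. Then it is homotopy equivalent to a block of dimension $n+1$.*

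*Proof.* Let $g$ be the metric of $M$, let $N$ be the union of the images, and let $\rho$ be the signed distance to $\partial N$, positive outside $N$. Choose $c>0$ and then $0<\rho_0<c/24$ such that $\{0\le\rho\le4\rho_0\}$ is a collar in the interior of $M$ whose level sets have principal curvatures at least $c$. Take a cutoff $0\le\chi\le1$ equal to $1$ on $\{\rho\le\rho_0\}$ and to $0$ on $\{\rho\ge2\rho_0\}$.

On $M\times[-1,1]$ consider
$$G=dt^2+e^{2a}g,\qquad a=t^2/2-\epsilon\chi t.$$
For $\epsilon=0$ this is a negatively curved warped product. Fix $0<\epsilon<1$ so small that $G$ is negatively curved. We also require that $\operatorname{Hess}_G\rho\ge\frac c2G$ on $\ker d\rho\cap\ker dt$ over the collar, for $|t|\le\epsilon$. On $\ker dt$ we have $\operatorname{Hess}_Gt=(t-\epsilon\chi)G$.

*The vertex pieces.* Consider the following broken line in the $(\rho,t)$-plane. It runs along $t=\epsilon/4$ for $\rho\ge3\rho_0$, goes straight from $(3\rho_0,\epsilon/4)$ to $(0,\epsilon/2)$, and continues along $\rho=0$ up to $t=3\epsilon/4$. Let $W_0$ be the union of $N\times[-\epsilon,3\epsilon/4]$ and the region over $M\setminus N$ between $t=-\epsilon$ and this line. Round the two corners of the line, and the two corners of $W_0$ over $\partial M$, in small neighborhoods.

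We claim that $\partial W_0$ is nearly convex away from the face $N\times\{3\epsilon/4\}$. The faces $t=-\epsilon$ and $t=\epsilon/4$ are strictly convex, by the formula for $\operatorname{Hess}_Gt$.

Along the rounded line, the outward conormal is $n_1d\rho+n_2dt$ with $n_1,n_2\ge0$. The space $\ker d\rho\cap\ker dt$ is a hyperplane in the tangent space of the boundary. On it, the second fundamental form is a positive multiple of
$$n_1\operatorname{Hess}_G\rho+n_2\operatorname{Hess}_Gt\ \ge\ \big(n_1c/2+n_2(t-\epsilon\chi)\big)G .$$
Where $\chi=0$, this is positive because $t>0$. Elsewhere the slope of the line gives $n_2\epsilon\le12\rho_0n_1$, so the coefficient is at least $n_1(c/2-12\rho_0)>0$.

Near $\partial M$ the same argument applies, with $\rho$ replaced by the signed distance to $\partial M$. There $\chi=0$, $n_1\ge0$, and $n_2$ has the sign of $t$ when it is nonzero. This proves the claim.

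*The necks.* Over $N$ we have $a=t^2/2-\epsilon t$, which is still decreasing at $t=3\epsilon/4$. For large $T$, extend this function from $[0,3\epsilon/4]$ to a smooth convex function $a$ on $[0,2T]$ such that
$$a(2T-t)=a(t),\qquad a'=-\epsilon/8\ \text{ on }[1,T-1],\qquad a''(T)>0 .$$
Then $a''+a'^2>0$ everywhere. Let $s(t)\in[0,1]$ be smooth, equal to $0$ for $t\le1$ and to $1$ for $t\ge T-1$, with $s',s''=O(1/T)$. Give $N_e\times[0,2T]$ the metric
$$dt^2+e^{2a(t)}g_{s(t)} .$$
Outside $[1,T-1]$ this is a warped product with negatively curved fiber and strictly convex warping function, so its curvature is negative.

On $[1,T-1]$, the shape operator of the slices is $-\frac\epsilon8I+\frac12s'g_s^{-1}\partial_sg_s$. It is negative definite for large $T$, and its $t$-derivative is $O(1/T)$. Its covariant derivative along a slice has norm $O(e^{-a}/T)$. By (3), the sectional curvature is at most
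$$-c'e^{-2a}\cos^2\vartheta+\frac CT\,e^{-a}|\sin\vartheta\cos\vartheta|-\frac{\epsilon^2}{100}\sin^2\vartheta,$$
with $c',C>0$ independent of $T$. For large $T$, this is a negative definite form in $e^{-a}|\cos\vartheta|$ and $|\sin\vartheta|$. The lateral boundary $\partial N_e\times[0,2T]$ is nearly convex, because its second fundamental form is positive definite on $T\partial N_e$.

Attach each $N_e\times[3\epsilon/4,\,2T-3\epsilon/4]$ to $W_0$, using $(j_{e,0},t)$ at one end and $(j_{e,1},2T-t)$ at the other. The metrics fit together smoothly. We get a compact negatively curved manifold with nearly convex boundary and the required homotopy type. Now apply Lemma 2.4(a). ∎

*Proof of Theorem 1.1.* By Proposition 4.1, the vertex groups are represented by parallelizable blocks $M_v$ of a common dimension $d$, in which the incident edge groups are represented by disjoint codimension zero blocks. For each edge, the gluing isomorphism is induced by a homotopy equivalence between its two blocks $N$ and $N'$. Both are parallelizable. By Proposition 5.1, $N\{\mathbb R^d\}$ and $N'\{\mathbb R^d\}$ are deformation equivalent by a diffeomorphism in this homotopy class. We use the same parameters $\mu>1$, $\Lambda$ and $L$ for all edges.

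Choose the defining function of $M_v$ equal to $-1$ on the edge blocks. Form $M_v\{\mathbb R^d\}$ with the same $\Lambda$ and $L$, but with $1$ in place of $\mu$. We may assume that $\Lambda$ and $L$ were chosen so that these are blocks too. They contain the blocks $N\{\mathbb R^d\}$ isometrically and disjointly in their interiors.

Proposition 6.1 now gives a block that is homotopy equivalent to a graph of spaces realizing the given graph of groups. Its fundamental group is $\pi$. ∎

*Proof of Corollary 1.2.* The vertex groups are quasiconvex in $\pi$ [9, 1.2]. So they belong to $\mathcal{CC}$ if $\pi$ does.

Conversely, the edge group is undistorted in $\pi$, hence in the vertex groups, so it is quasiconvex in them. Its malnormality in $\pi$ means that the stabilizers of distinct edges of the Bass–Serre tree intersect trivially. Thus the edge groups at each vertex form a malnormal family, and Theorem 1.1 applies. ∎

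## §7. Negatively curved thickenings

Following [22] and [5], a *thickening* of a finite complex $K$ is a compact manifold $V$ of dimension at least $\dim K+3$ that is simple homotopy equivalent to $K$, and for which $\pi_1(\partial V)\to\pi_1(V)$ is an isomorphism. Its interior is an *open thickening*. By Wall [22, 5.1], thickenings of dimension $n>\max\{5,2\dim K\}$ are determined up to diffeomorphism by the pullbacks to $K$ of their stable tangent bundles.

**Proposition 7.1.** *Let $K$ be a finite complex that is homotopy equivalent to a block $N$. Then every thickening of $K$ of dimension $n>\max\{5,\,2\dim K,\,2\dim N\}$ admits a block metric.*

*Proof.* Let $V$ be such a thickening, and let $f:N\to V$ be the homotopy equivalence through $K$. Since $n-\dim N>\dim N$, there is a bundle $\xi$ over $N$ of rank $n-\dim N$ with $TN\oplus\xi\cong f^*TV$.

This rank is at least three, so the inclusion of the boundary of $N\{\xi\}$ is an isomorphism on fundamental groups. The Whitehead group of a torsion-free word-hyperbolic group vanishes [4]. Hence $N\{\xi\}$ is a thickening of $K$ with the same stable tangent bundle as $V$. By Wall's theorem it is diffeomorphic to $V$. ∎

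*Proof of Corollary 1.5.* By Theorem 1.1, the aspherical complex $K$ is homotopy equivalent to a block. Apply Proposition 7.1 and then Lemma 2.2. ∎

## References

1. S. Alexander, I. D. Berg and R. Bishop, *Geometric curvature bounds in Riemannian manifolds with boundary*, Trans. Amer. Math. Soc. 339 (1993), 703–716.
2. M. T. Anderson, *Metrics of negative curvature on vector bundles*, Proc. Amer. Math. Soc. 99 (1987), 357–363.
3. M. Baker and D. Cooper, *A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds*, J. Topol. 1 (2008), 603–642.
4. A. Bartels, W. Lück and H. Reich, *The K-theoretic Farrell–Jones conjecture for hyperbolic groups*, Invent. Math. 172 (2008), 29–70.
5. I. Belegradek, *Counting open negatively curved manifolds up to tangential homotopy equivalence*, arXiv preprint, 1998.
6. A. Besse, *Einstein manifolds*, Springer, 1987.
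7. M. Bestvina and M. Feighn, *A combination theorem for negatively curved groups*, J. Differential Geom. 35 (1992), 85–101.
8. B. H. Bowditch, *Geometrical finiteness with variable negative curvature*, Duke Math. J. 77 (1995), 229–274.
9. B. H. Bowditch, *Cut points and canonical splittings of hyperbolic groups*, Acta Math. 180 (1998), 145–186.
10. S. Brown, *A gluing theorem for negatively curved complexes*, J. London Math. Soc. 93 (2016), 741–762.
11. R. Canary, M. Stover and K. Tsouvalas, *New nonlinear hyperbolic groups*, Bull. London Math. Soc. 51 (2019), 547–553.
12. F. T. Farrell and L. E. Jones, *Negatively curved manifolds with exotic smooth structures*, J. Amer. Math. Soc. 2 (1989), 899–908.
13. F. T. Farrell and P. Ontaneda, *On the topology of the space of negatively curved metrics*, J. Differential Geom. 86 (2010), 273–301.
14. R. E. Greene and H. Wu, *$C^\infty$ convex functions and manifolds of positive curvature*, Acta Math. 137 (1976), 209–245.
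15. M. Gromov, *Sign and geometric meaning of curvature*, Rend. Sem. Mat. Fis. Milano 61 (1991), 9–123.
16. T. Hsu and D. T. Wise, *Cubulating malnormal amalgams*, Invent. Math. 199 (2015), 293–331.
17. H. Izeki, T. Kondo and S. Nayatani, *The fixed-point property of random groups*, Ann. Global Anal. Geom. 35 (2009), 363–379.
18. M. Kapovich, *Hyperbolic manifolds and discrete groups*, Birkhäuser, 2001.
19. B. Mazur, *Stable equivalence of differentiable manifolds*, Bull. Amer. Math. Soc. 67 (1961), 377–384.
20. OpenAI, *A hyperbolic group with no geometric CAT(0) action*, preprint, 2026, github.com/openai/math.
21. S. Pigola and G. Veronelli, *The smooth Riemannian extension problem*, Ann. Sc. Norm. Super. Pisa Cl. Sci. 20 (2020).
22. C. T. C. Wall, *Classification problems in differential topology IV. Thickenings*, Topology 5 (1966), 73–94.
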